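\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{teor}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vol}{{\rm vol}_g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Sharp Sobolev inequalities of arbitrary order]{Sharp Sobolev inequalities of arbitrary order and their stability on Riemannian manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a complete open $n$-manifold with nonnegative Ricci curvature and asymptotic volume ratio $\theta$. For every real order $k>0$ and every $1<p<n/k$, we prove that the optimal constant in the $k$-th order $L^p$-Sobolev inequality on $(M,g)$ is exactly $\theta^{-k/n}$ times the Euclidean one, and that it can be attained only on $\R^n$. This removes both additional hypotheses from a volume non-collapsing theorem of Barbosa and Krist\'aly, gives its converse, and solves their problem on higher orders. For $p=2$ and $n\geq3$ we also prove a quantitative version: a function with deficit $\delta$ is, in the sense of densities, $O(\delta^{1/n})$-close to a bubble, and at the scale of this bubble the volume ratio is $\theta(1+O(\delta^{1/n}))$. The constants depend only on $n$ and $k$, and the exponent $1/n$ is optimal.
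\end{abstract}

\maketitle

\section{Introduction}

Under nonnegative Ricci curvature, the optimal first-order Sobolev constants are determined by a single geometric quantity. Let $(M,g)$ be a connected, complete, open Riemannian manifold of dimension $n\geq 2$ with ${\rm Ric}\geq0$; \emph{these assumptions are kept throughout the paper}. By the Bishop--Gromov theorem, the ratio $\vol[B(x,r)]/(\omega_nr^n)$, where $\omega_n$ is the volume of the Euclidean unit ball, decreases as $r\to\infty$ to a number $\theta\in[0,1]$ independent of $x$, the \emph{asymptotic volume ratio}. Ledoux \cite{Led} proved that $\R^n$ is the only such manifold on which the first-order Sobolev inequality holds with the Euclidean constant. After Brendle's isoperimetric inequality \cite{Bre}, Balogh and Krist\'aly \cite{BaK} showed that the optimal constant is always $\theta^{-1/n}$ times the Euclidean one. Nobili and Violo \cite{NV1,NV2} proved by compactness, hence with no rate, that almost extremal functions are close to bubbles.

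The second-order inequality $\|u\|_{2n/(n-4)}^2\leq C\|\Delta_gu\|_2^2$, $n\geq5$, was studied by Barbosa and Krist\'aly \cite{BK}. Denoting by $K_0$ its optimal Euclidean constant, they derived from it the bound $\theta\geq(K_0/C)^{n/4}$ under two further hypotheses:
\begin{equation}\label{extra}
\rho\Delta_g\rho\geq n-5\qquad\text{and}\qquad C\leq\tfrac{n+2}{n-2}K_0,
\end{equation}
where $\rho$ is the distance from some point. In \cite[Section 3]{BK} they asked whether these hypotheses can be dropped, and whether there are analogues of order $k\geq3$. Farkas and Kaj\'ant\'o \cite{FK} later obtained inequalities of integer order with constants expressed through $\theta$ by iterating Talenti's comparison principle; their second-order sharpness result still assumes the first condition in \eqref{extra}. Recently, Li, Wu and Zhou \cite{LWZ} treated the second-order $L^2$ problem without that condition, and showed that its Euler--Lagrange equation has positive finite energy solutions only on $\R^n$. For the borderline Moser--Trudinger inequalities, see Fontana, Morpurgo and Qin \cite{FMQ}.

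Our purpose is to find the optimal constant for all orders and exponents, and then to describe the almost extremal functions with a sharp rate. Put $L=-\Delta_g$, let $k$ be a \emph{real} number, and consider either of the cases
\begin{itemize}
\item[(A)] $D=L^{k/2}$, with $k>0$ and $1<p<n/k$;
\item[(B)] $D=\nabla L^{(k-1)/2}$, with $k>1$ and $1\leq p<n/k$.
\end{itemize}
With $q=np/(n-kp)$, the Sobolev inequality of order $k$ is
$$\|u\|_{q}\leq C\|Du\|_{p},\qquad\forall u\in C_0^\infty(M).\eqno{({\bf SI})_C}$$
Let $S(M)\in(0,\infty]$ be its optimal constant and $S_0=S(\R^n)<\infty$. We say that a finite $S(M)$ is \emph{attained} if there is an extremal in the completion of $C_0^\infty(M)$; that is, if there are $u_j\in C_0^\infty(M)$ such that $Du_j$ has a nonzero limit in $L^p$ and $\|u_j\|_q/\|Du_j\|_p\to S(M)$.

\begin{teor}\label{main}
In both cases {\rm(A)} and {\rm(B)} the following hold.
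\begin{itemize}
\item[(i)] $S(M)=\theta^{-k/n}S_0$, with $S(M)=\infty$ if $\theta=0$. Equivalently, for any $C>0$, the manifold $(M,g)$ supports $({\bf SI})_C$ if and only if
$$\vol[B(x,r)]\geq(S_0/C)^{n/k}\omega_nr^n\quad\text{for all }x\in M,\ r>0.$$
\item[(ii)] If $S(M)$ is finite and attained, then $(M,g)$ is isometric to $\R^n$.
\end{itemize}
\end{teor}

\begin{remark}\rm
For $p=2$, Lieb's theorem \cite{Lieb} gives
$$S_0^2=\Lambda_k:=(4\pi)^{-k}\frac{\Gamma(\frac n2-k)}{\Gamma(\frac n2+k)}\left(\frac{\Gamma(n)}{\Gamma(\frac n2)}\right)^{2k/n},\qquad \Lambda_2=K_0.$$
Thus the case $p=2$, $k\in\mathbb N$ answers all three questions of \cite{BK}. We claim no novelty for $k=p=2$, see \cite{LWZ}, for the classical case $k=1$, $p=2$, or for the upper bound on $S(M)$ when $D$ is a differential operator, see \cite{FK}.
\end{remark}

As in \cite{BK}, the volume bound has topological consequences. Let $\alpha_{MP}(j,n)$ be the Munn--Perelman constants, see \cite{Munn} and \cite[Section 1]{BK}.

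\begin{teor}\label{top}
Assume that $(M,g)$ supports $({\bf SI})_C$ and put $\kappa=(C/S_0)^{n/k}$. Then
\begin{itemize}
\item[(i)] $\kappa\geq1$, and $\kappa=1$ is possible only if $(M,g)$ is isometric to $\R^n$;
\item[(ii)] $\pi_1(M)$ has at most $\kappa$ elements;
\item[(iii)] if $\kappa<\alpha_{MP}(j,n)^{-1}$ for some $1\leq j\leq n$, then $\pi_1(M)=\dots=\pi_j(M)=0$;
\item[(iv)] if $\kappa\leq1+\varepsilon_n$, where $\varepsilon_n>0$ depends only on $n$, then $M$ is diffeomorphic to $\R^n$.
\end{itemize}
\end{teor}

Since there are no extremals when $\theta<1$, it is natural to ask where the almost extremals live and what they look like. Let $p=2$ and $\theta>0$, and define the \emph{deficit} of $u\neq0$ by
$$\delta(u)=\theta^{-2k/n}\Lambda_k\frac{\|L^{k/2}u\|_2^2}{\|u\|_q^2}-1\geq0.$$
Let $W_\lambda(r)=c_n\lambda^n(\lambda^2+r^2)^{-n}$, where $c_n$ is chosen so that $W_\lambda(|x|)$ has integral $1$ on $\R^n$. For every $k$, the Euclidean extremals are the multiples and translates of the functions $W_\lambda^{1/q}$, see \cite{Lieb}.

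\begin{teor}\label{stab}
Let $n\geq3$, $0<k<n/2$, $q=2n/(n-2k)$ and $\theta>0$.
\begin{itemize}
\item[(i)] For every nonzero $u\in C_0^\infty(M)$ there are $x_0\in M$ and $\lambda>0$ such that, with $\rho=d(x_0,\cdot)$,
\begin{equation}\label{stability}
\int_M\left|\frac{|u|^q}{\|u\|_q^q}-\frac{W_\lambda(\rho)}{\theta}\right|{\rm d}v_g+\left(\frac{\vol[B(x_0,\lambda)]}{\theta\omega_n\lambda^n}-1\right)\leq C_{n,k}\,\delta(u)^{1/n},
\end{equation}
where $C_{n,k}$ depends only on $n$ and $k$.
\item[(ii)] For all such $n,k$ and every $\theta\in(0,1)$ there is a manifold with nonnegative sectional curvature and asymptotic volume ratio $\theta$ on which {\rm(i)} fails, for any constant, when $1/n$ is replaced by a larger exponent.
\end{itemize}
\end{teor}

\begin{remark}\rm
Both terms on the left of \eqref{stability} are nonnegative, and the constant does not depend on $\theta$. On $\R^n$ the estimate holds with exponent $1/2$ by Chen, Frank and Weth \cite{CFW}, so curvature really changes the rate. To our knowledge Theorem \ref{stab} is new even for $k=1$, although the qualitative results of \cite{NV1,NV2} use a stronger distance, the gradient norm. In positive curvature, a quantitative first-order result on the distribution of almost extremals is due to Fathi and Violo \cite{FV}.
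\end{remark}

\section{Proof of Theorems \ref{main}\&\ref{top}}\label{sec2}

Set $m=\theta^{-1}v_g$ if $\theta>0$, and $m=v_g$ otherwise. \emph{From now on, all norms and pairings $\la\cdot,\cdot\ra$ on $M$ refer to $m$.} If $\theta>0$, then
\begin{equation}\label{BG}
m(B(x,r))/(\omega_nr^n)\searrow1\quad\text{as }r\to\infty,
\end{equation}
and, since $1/p-1/q=k/n$, Theorem \ref{main} (i) states that the optimal constant $S_m$ with respect to $m$ equals $S_0$. We write $\rho=d(x_0,\cdot)$, where $x_0$ is arbitrary in this section, and
$$P_t=e^{-tL},\qquad I_\beta f=\frac1{\Gamma(\beta/2)}\int_0^\infty t^{\beta/2-1}P_tf\dd t .$$
A superscript $0$ marks the corresponding operators on $\R^n$. Radial functions on $\R^n$ are identified with their profiles, and $\K$ is the cone of radial nonincreasing functions tending to $0$ at infinity. The Euclidean heat flow and resolvents preserve $\K$. For Lipschitz $\phi\in\K$, differentiating the convolution gives
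\begin{equation}\label{sinh}
-(P_t^0\phi)'(r)=(4\pi t)^{-n/2}\int_{\R^n}|\phi'(|y|)|\,e^{-\frac{r^2+|y|^2}{4t}}\,\frac{y_1}{|y|}\sinh\frac{ry_1}{2t}\dd y.
\end{equation}
By the semigroup property, it follows that $(P_t^0\phi)'<0$ on $(0,\infty)$ for every nonzero $\phi\in\K\cap L^2$.

We use two groups of known results. First, let $\theta>0$. By Brendle \cite{Bre}, see also \cite{BaK}, the perimeter with respect to $m$ of a bounded set satisfies
\begin{equation}\label{iso}
{\rm Per}(\Omega)\geq n\omega_n^{1/n}m(\Omega)^{1-1/n},
\end{equation}
and equality for a nonempty smooth open set forces $(M,g)$ to be isometric to $\R^n$. For a function $f$ on $M$, let $f^\star\in\K$ be defined by $|\{f^\star>a\}|=m(\{|f|>a\})$, $a>0$. The map $f\mapsto f^\star$ preserves $L^r$-norms, does not increase $L^r$-distances, and satisfies the Hardy--Littlewood inequality $\la f,h\ra\leq\la f^\star,h^\star\ra$. Inequality \eqref{iso} implies the P\'olya--Szeg\H o inequality, see \cite{BaK}:
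\begin{equation}\label{PS}
\|\nabla f^\star\|_r\leq\|\nabla f\|_r,\qquad f\in W^{1,r}(M),\quad 1<r<\infty.
\end{equation}
Letting $r\downarrow1$, we get it also for $r=1$ and $f\in W^{1,1}\cap W^{1,2}$.

Second, for any $\theta\geq0$ we have $P_t1=1$ and the estimates of Li and Yau \cite{LY}, see also \cite[Section 3.1]{FMQ}. Namely, for bounded $f\geq0$ and for the Riemannian heat kernel $p_t$,
\begin{gather}
|\nabla P_tf|^2\leq P_tf\left(\Delta_gP_tf+\frac n{2t}P_tf\right),\label{LY}\\
p_t(x,y)+\sqrt t\,|\nabla_xp_t(x,y)|\leq c\,\vol[B(x,\sqrt t)]^{-1}e^{-d(x,y)^2/(ct)},\label{gauss}
\end{gather}
where $c=c(n)$. By volume doubling and Schur's test, \eqref{gauss} gives
\begin{equation}\label{grad}
\|\nabla P_tf\|_r\leq c(n)t^{-1/2}\|f\|_r,\qquad1\leq r\leq\infty.
\end{equation}

The proof of Theorem \ref{main} has five steps. The first two bound the heat flow of $M$ from both sides by the Euclidean one.

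\medskip
{\bf Step 1.} {\it Comparison from above via rearrangement.} Let $\theta>0$. We claim that
\begin{equation}\label{conc}
\la(P_tf)^\star,h\ra\leq\la P_t^0f^\star,h\ra,\qquad0\leq f\in L^2(M),\quad h\in\K\cap L^2.
\end{equation}
This is a global form of Bandle's comparison \cite{Ban}; see \cite{CMW} for domains in manifolds, and \cite{MV} for its link with \eqref{PS}. We include a proof.

Let $\tau>0$, $G=(1+\tau L)^{-1}$, $v=Gf$ and $N(r)=\int_{|x|<r}(f^\star-v^\star)\dd x$. If $m(A)=\omega_nr^n$, then $0\leq G1_A\leq1$ and $\|G1_A\|_1\leq m(A)$, so $\la v,1_A\ra=\la f,G1_A\ra\leq\int_{|x|<r}f^\star$. Taking the supremum over $A$ gives $N\geq0$. For $0<r_1<r_2$, test the equation $v+\tau Lv=f$ with
$$z=\min\{(v-v^\star(r_2))_+,\,v^\star(r_1)-v^\star(r_2)\}.$$
By \eqref{PS}, the Hardy--Littlewood inequality and the identity $\la v,z\ra=\la v^\star,z^\star\ra$,
$$\tau\int_{r_1}^{r_2}n\omega_nr^{n-1}|(v^\star)'|^2\dd r\leq\tau\|\nabla z\|_2^2=\la f-v,z\ra\leq\la f^\star-v^\star,z^\star\ra=\int_{r_1}^{r_2}N|(v^\star)'|\dd r.$$
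As $N\geq0$, this yields $\tau n\omega_nr^{n-1}|(v^\star)'|\leq N$ for a.e.\ $r$. Multiplying by $|\varphi'|$, where $\varphi=G^0h\in\K$, and integrating, we get $\tau\la\nabla v^\star,\nabla\varphi\ra\leq\la f^\star-v^\star,\varphi\ra$. This means that $\la(Gf)^\star,h\ra\leq\la f^\star,G^0h\ra$. Iterating $j$ times with $\tau=t/j$ and letting $j\to\infty$ proves \eqref{conc}.

By the Hardy--Littlewood inequality and monotone convergence, and then by duality, we obtain
\begin{equation}\label{riesz}
\la h,P_tf\ra\leq\la h^\star,P_t^0f^\star\ra,\qquad\|I_\beta f\|_r\leq\|I^0_\beta f^\star\|_r\quad(1<r<\infty)
\end{equation}
for all $f,h\geq0$ on $M$ whose superlevel sets at positive levels have finite measure.

\medskip
{\bf Step 2.} {\it Comparison from below via the distance function.} For any $\theta\geq0$ and any continuous, compactly supported $\phi\in\K$, we claim that
\begin{equation}\label{CY}
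P_t(\phi\circ\rho)\geq(P_t^0\phi)\circ\rho.
\end{equation}
The idea is that of Cheeger and Yau \cite{CY}. Let first $\phi\in\K$ be a Schwartz function; then so is $\varphi=G^0\phi$. Since $\varphi'\leq0$, the Laplacian comparison $\Delta_g\rho\leq(n-1)/\rho$ gives $\Delta_g(\varphi\circ\rho)\geq(\Delta\varphi)\circ\rho$ in the sense of distributions. Hence $z=\varphi\circ\rho-G(\phi\circ\rho)\in W^{1,2}(M)$ satisfies $z+\tau Lz\leq0$, and testing with $z_+$ gives $z\leq0$. Iterating as in Step 1, we obtain \eqref{CY} for Schwartz $\phi\in\K$. The claim follows by uniform approximation.

\medskip
{\bf Step 3.} {\it Reduction to potentials.} Put $\beta=k$ and $\N(f)=\|f\|_p$ in case (A); put $\beta=k-1$ and $\N(f)=\|\nabla f\|_p$ in case (B). Thus $\|Du\|_p=\N(L^{\beta/2}u)$. We claim that, for any $\theta\geq0$, the number $S_m$ is also the optimal constant in
\begin{equation}\label{pot}
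\|I_\beta f\|_q\leq C\N(f),\qquad0\leq f\in C_0^\infty(M).
\end{equation}
Note that \eqref{pot} extends to all $0\leq f\in W^{1,p}(M)$ by density and Fatou's lemma. We have no cut-off functions with controlled higher derivatives, so we use finite propagation speed instead, as in \cite{CGT}. For related density results see Strichartz \cite{Str}.

Let $\mathcal F$ be the Fr\'echet space of smooth functions for which all the seminorms $\|L^ju\|_1+\|L^ju\|_\infty$, $j=0,1,\dots$, are finite, and let $\mathcal F_0$ be the closure of $C_0^\infty(M)$ in $\mathcal F$. The operators $P_t$ do not increase these seminorms, and $\|P_tu-u\|_r\leq t\|Lu\|_r$. The formulas
$$L^\sigma u=c_\sigma\int_0^\infty\frac{u-P_tu}{t^{1+\sigma}}\dd t\quad(0<\sigma<1),\qquad u=\int_0^\infty e^{-t}P_t(u+Lu)\dd t$$
and \eqref{grad} show that $L^{\beta/2}$ is continuous on $\mathcal F$ and that $\mathcal F$ embeds in every $W^{1,r}$. In particular, $({\bf SI})_C$ extends to $\mathcal F_0$.

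Let $f\in C_0^\infty(M)$. The function $f_s=\cos(s\sqrt L)f$ is smooth, it is supported within distance $|s|$ of ${\rm supp}\,f$, and $\|L^jf_s\|_2\leq\|L^jf\|_2$. By \eqref{gauss} and the Bishop--Gromov theorem,
$$|v(x)|\leq c\,\vol[B(x,1)]^{-1/2}\|(1+L)^nv\|_2\leq c'(1+\rho(x))^{n/2}\|(1+L)^nv\|_2$$
for $v\in C_0^\infty(M)$. So each seminorm of $f_s$ is $O((1+|s|)^{n/2})$. It follows that the functions $(4\pi t)^{-1/2}\int_{-T}^Te^{-s^2/4t}f_s\dd s\in C_0^\infty(M)$ converge to $P_tf$ in $\mathcal F$ as $T\to\infty$. Hence $P_tf\in\mathcal F_0$, and for $\varepsilon>0$
$$u_\varepsilon:=(\varepsilon+L)^{-\beta/2}f=\frac1{\Gamma(\beta/2)}\int_0^\infty t^{\beta/2-1}e^{-\varepsilon t}P_tf\dd t\in\mathcal F_0.$$
The operator $T_\varepsilon=\varepsilon(\varepsilon+L)^{-1}$ is a contraction on each $L^r$, and the Taylor coefficients of $(1-x)^{\beta/2}$ are absolutely summable. Therefore
$$L^{\beta/2}u_\varepsilon-f=(1-T_\varepsilon)^{\beta/2}f-f=A_\varepsilon T_\varepsilon f=T_\varepsilon A_\varepsilon f,$$
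where $A_\varepsilon$ is bounded on each $L^r$, uniformly in $\varepsilon$. Since $M$ has infinite volume, $L$ is injective on $L^2$. So $T_\varepsilon f\to0$ in $L^2$, and by interpolation in $L^p$ for $1<p<\infty$. Moreover, \eqref{grad} gives $\|\nabla T_\varepsilon v\|_p\leq c\sqrt\varepsilon\|v\|_p$ for all $p\geq1$. In both cases we conclude that
\begin{equation}\label{dense}
\N(L^{\beta/2}u_\varepsilon-f)\to0\quad\text{as }\varepsilon\to0.
\end{equation}
If $f\geq0$, then $u_\varepsilon\uparrow I_\beta f$. Thus $({\bf SI})_C$ implies \eqref{pot}.

Conversely, let $u\in C_0^\infty(M)$. By the spectral theorem $(\varepsilon+L)^{-\beta/2}L^{\beta/2}u\to u$ in $L^2$, whence
\begin{equation}\label{dom}
|u|\leq I_\beta|L^{\beta/2}u|.
\end{equation}
As $|L^{\beta/2}u|\in W^{1,p}$, inequality \eqref{pot} implies $({\bf SI})_C$.

\medskip
{\bf Step 4.} {\it The optimal constant.} Let $\theta>0$. By \eqref{riesz}, Step 3 on $\R^n$ and \eqref{PS},
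\begin{equation}\label{chain}
\|I_\beta|f|\|_q\leq\|I_\beta^0f^\star\|_q\leq S_0\N(f^\star)\leq S_0\N(f),\qquad f\in\mathcal F.
\end{equation}
Hence $S_m\leq S_0$. On $\R^n$, rearranging and then mollifying with a kernel in $\K\cap C_0^\infty$ shows that
$$S_0=\sup\{\|I^0_\beta\phi\|_q/\N(\phi):\ 0\neq\phi\in\K\cap C_0^\infty\}.$$
Fix such a $\phi$ and let $f_R=\phi(\rho/R)$; potentials of radial functions also serve as test functions in \cite{FMQ,LWZ}. By \eqref{CY},
\begin{equation}\label{low}
I_\beta f_R\geq R^\beta(I_\beta^0\phi)(\rho/R).
\end{equation}
Since $I^0_\beta\phi\in\K$ and $|\nabla\rho|=1$ a.e., \eqref{BG} gives
$$\|I_\beta f_R\|_q\geq R^{\beta+n/q}\|I^0_\beta\phi\|_q,\qquad\N(f_R)=(1+o(1))R^{\beta+n/q}\N(\phi)\quad\text{as }R\to\infty.$$
Thus $S_m\geq S_0$. If $\theta=0$, take $\phi$ supported in the unit ball. Then \eqref{low} gives $\|I_\beta f_R\|_q/\N(f_R)\geq cR^k\vol[B(x_0,R)]^{-k/n}\to\infty$. This proves (i).

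\medskip
{\bf Step 5.} {\it Extremals force flatness.} Let $\theta>0$ and let $(u_j)$ be as in the definition of attainment. Define $r>1$ by $1/r=1/q+\beta/n$. The functions $L^{\beta/2}u_j$ converge in $L^r$: in case (A) we have $r=p$, and in case (B) we use the first-order Sobolev inequality, which follows from \eqref{PS}. Let $f$ be the modulus of their limit. By \eqref{riesz} and the Hardy--Littlewood--Sobolev inequality, $I_\beta$ is bounded from $L^r$ to $L^q$. Passing to the limit in \eqref{dom} and \eqref{chain}, we find $\|I_\beta f\|_q=\|I^0_\beta f^\star\|_q>0$.

For $h=(I_\beta f)^{q-1}$, H\"older's inequality now gives $\la h,I_\beta f\ra\geq\la h^\star,I^0_\beta f^\star\ra$. So, by \eqref{riesz},
\begin{equation}\label{equal}
\la h,P_tf\ra=\la h^\star,P^0_tf^\star\ra\quad\text{for a.e. }t>0.
\end{equation}
Write $f=f_1+f_2$, where $f_1=\min\{(f-a)_+,a\}\neq0$ and $a>0$ is small. Both summands are nondecreasing functions of $f$, so $f^\star=f_1^\star+f_2^\star$, and by \eqref{riesz} the equality \eqref{equal} holds for each of them. The same applies to $h$. We may therefore assume that $f,h\in L^1\cap L^\infty$ are nonzero and, by continuity, that \eqref{equal} holds for all $t$.

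Put $\psi=P_1^0h^\star$. Then $\la\psi,P^0_tf^\star\ra=\la h,P_1P_tf\ra\leq\la\psi,(P_tf)^\star\ra$, that is,
$$\int_0^\infty|\psi'(s)|\int_{|x|<s}\left(P_t^0f^\star-(P_tf)^\star\right){\rm d}x\dd s\leq0.$$
The inner integrals are nonnegative by \eqref{conc}, and $\psi'<0$. Hence $(P_tf)^\star=P^0_tf^\star$ for all $t>0$. Differentiating $\|P_tf\|_2^2=\|P_t^0f^\star\|_2^2$, we see that $v=P_1f$ satisfies $\|\nabla v\|_2=\|\nabla v^\star\|_2$.

The function $v$ is smooth, Lipschitz and integrable, so it tends to $0$ at infinity by \eqref{BG}. The profile $v^\star=P_1^0f^\star$ has negative derivative. Let $V(a)=m(\{v>a\})$. For every regular value $a\in(0,\max v)$, the Cauchy--Schwarz inequality and \eqref{iso} give
$$\int_{\{v=a\}}|\nabla v|\geq\frac{{\rm Per}(\{v>a\})^2}{-V'(a)}\geq\frac{n^2\omega_n^{2/n}V(a)^{2-2/n}}{-V'(a)}=\int_{\{v^\star=a\}}|\nabla v^\star|,$$
the surface measure on $M$ being normalized like $m$. By the coarea formula, equality holds for a.e.\ $a$. So a smooth bounded open set achieves equality in \eqref{iso}, and (ii) follows. \hfill$\square$

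\medskip
{\it Proof of Theorem \ref{top}.} Theorem \ref{main} gives $\theta\geq1/\kappa$. Now (i) is the Bishop--Gromov theorem with its equality case. The order of $\pi_1(M)$ is at most $1/\theta$ by Anderson \cite{And} and Li \cite{Li}. If $\theta>\alpha_{MP}(j,n)$, the first $j$ homotopy groups vanish by Munn \cite[Theorem 1.2]{Munn}. Finally, $M$ is diffeomorphic to $\R^n$ when $\theta$ is close enough to $1$, by Cheeger and Colding \cite{CC2}. \hfill$\square$

\section{Proof of Theorem \ref{stab}}

(i) We normalize $\|u\|_q=1$ and write $\delta=\delta(u)$, $\eta=\delta^{1/n}$ and $q'=q/(q-1)$. Thus $\Lambda_k\|L^{k/2}u\|_2^2=1+\delta$. Here $\delta>0$, since by Theorem \ref{main} (ii) and \cite{Lieb} no extremal has compact support. The constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $n$, $k$ and on auxiliary functions chosen independently of $M$ and $u$. The left side of \eqref{stability} is at most $3$ for large $\lambda$, so we may assume that $\delta$ is smaller than a constant depending on $n$ and $k$.

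We first find a measurable ``radius'' $b$ whose functions evolve under $P_t$ almost as in $\R^n$. We then show that $b$ is close to the distance from a point. The use of Bochner's formula followed by integration along geodesics, in Steps 3 and 4, is modelled on Cheeger and Colding \cite{CC1}.

\medskip
{\bf Step 1.} {\it A measurable radius.} For nonnegative unit vectors $v_1,v_2$ of $L^q$, put $H(v_1,v_2)=\|v_1^{q/2}-v_2^{q/2}\|_2$. Then
\begin{equation}\label{hell}
H(v_1,v_2)^2\asymp1-\la v_1^{q-1},v_2\ra,\qquad\|v_1^q-v_2^q\|_1\lesssim H(v_1,v_2)\lesssim\|v_1-v_2\|_q.
\end{equation}
The first relation follows from $x^q/q'+y^q/q-x^{q-1}y\asymp(x^{q/2}-y^{q/2})^2$ for $x,y\geq0$. The others follow from H\"older's inequality, as $q>2$.

Let $f\geq0$ and $\|f\|_{q'}=1$. By \eqref{dom}, $\la f,|u|\ra\leq\|I_kf\|_2\|L^{k/2}u\|_2$. Using \eqref{riesz}, the identity $I^0_{2k}=I^0_kI^0_k$, and the Euclidean inequality and its dual, we get
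\begin{equation}\label{dual}
\frac{\Lambda_k}{1+\delta}\la f,|u|\ra^2\leq\|I_kf\|_2^2\leq\|I_k^0f^\star\|_2^2\leq\|I^0_{2k}f^\star\|_q\leq\Lambda_k.
\end{equation}
Take $f=|u|^{q-1}$ and $v=I_{2k}^0f^\star/\|I_{2k}^0f^\star\|_q\in\K$. By \eqref{dual},
$$\la f^\star,v\ra\geq(1+\delta)^{-1},\qquad\Lambda_k\|(-\Delta)^{k/2}v\|_2^2\leq1+\delta.$$
The theorem of Chen, Frank and Weth \cite{CFW} states that, for $0<k<n/2$, the squared distance in $\dot H^k(\R^n)$ from any $v$ to the set of extremals is $\lesssim\Lambda_k\|(-\Delta)^{k/2}v\|_2^2-\|v\|_q^2$. So our $v$ is $O(\sqrt\delta)$-close in $L^q$ to an extremal. Rearranging and normalizing this extremal, we obtain $\|v-W_\lambda^{1/q}\|_q\lesssim\sqrt\delta$ for some $\lambda>0$. The statement is invariant under scaling of $g$, so we assume that $\lambda=1$. Put
$$W=W_1,\qquad U=W^{1/q},\qquad\Phi=U^{q-1}=c(1+r^2)^{-(n+2k)/2}.$$
By \eqref{hell}, $H(u^\star,U)\leq H(u^\star,v)+H(v,U)\lesssim\sqrt\delta$.

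There is a measurable $b:M\to[0,\infty)$ with $m(\{b<r\})=\omega_nr^n$ for all $r$ and $|u|=u^\star\circ b$ a.e. Indeed, on a ball $B(y,R)\supset{\rm supp}\,u$ this is Ryff's theorem \cite[Chapter 2, Section 7]{BS}, and outside the ball we put $\omega_nb(x)^n=m(B(y,d(x,y)))$. For radial $\phi$ write $J\phi=\phi\circ b$. The map $J$ preserves integrals, and $(J\phi)^\star=\phi$ for $\phi\in\K$. By \eqref{hell},
\begin{equation}\label{uJW}
\||u|^q-JW\|_1\lesssim\sqrt\delta,\qquad 1-\la J\Phi,|u|\ra\lesssim\delta.
\end{equation}
Define
$$\D_t(\phi,\psi)=\la\psi,P_t^0\phi\ra-\la J\psi,P_tJ\phi\ra,\qquad\D(t)=\D_t(\Phi,\Phi).$$
By \eqref{riesz}, the bilinear form $\D_t$ is nonnegative on pairs of functions in $\K$. Applying \eqref{dual} to $f=J\Phi$, we obtain
\begin{equation}\label{Dint}
\int_0^\infty t^{k-1}\D(t)\dd t=\Gamma(k)\left(\|I_k^0\Phi\|_2^2-\|I_kJ\Phi\|_2^2\right)\lesssim\delta.
\end{equation}
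For a radial Lipschitz function $\phi$ vanishing at infinity, not necessarily monotone, let $[\phi]={\rm ess\,sup}\,|\phi'/\Phi'|$. Since $|\Phi'(r)|\asymp r(1+r)^{-n-2k-2}$, this is finite for every radial $\phi\in C_0^\infty(\R^n)$. The layer cake formula gives
$$\D_t(\phi,\psi)=\int_0^\infty\!\!\int_0^\infty\phi'(r)\psi'(s)\,\D_t(1_{\{|x|<r\}},1_{\{|x|<s\}})\dd r\dd s,$$
and the last factor is nonnegative. Hence
\begin{equation}\label{Ddom}
|\D_t(\phi,\psi)|\leq[\phi][\psi]\,\D(t).
\end{equation}

\medskip
{\bf Step 2.} {\it An approximate paraboloid.} Fix $w_0\in\K\cap C_0^\infty$ with $w_0=1-r^2/2$ for $r\leq1$. Let $j$ be the least integer with $j\geq k+2$, and put
$$\phi=(1-\Delta)^jw_0,\qquad w=(1+L)^{-j}J\phi.$$
By elliptic regularity $w\in C^3$. By the contractivity of the resolvent and \eqref{grad},
\begin{equation}\label{bounds}
\|w\|_2+\|w\|_\infty+\|\nabla w\|_\infty+\|\Delta_gw\|_\infty\lesssim1.
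\end{equation}
In particular $w\to0$ at infinity, by \eqref{BG}. We claim that both pairs $(z,z_0)=(w,w_0)$ and $(z,z_0)=(\Delta_gw,\Delta w_0)$ satisfy
\begin{equation}\label{ws}
|\la z-Jz_0,J\psi\ra|\lesssim[\psi]\,\delta\quad\text{for radial }\psi\in C_0^\infty,\qquad\|z-Jz_0\|_2^2\lesssim\delta.
\end{equation}
By linearity it suffices to treat $z=(1+L)^{-i}J\phi$ and $z_0=(1-\Delta)^{j-i}w_0$ for $i\in\{j-1,j\}$. In this case
$$\la Jz_0-z,J\psi\ra=\int_0^\infty\frac{t^{i-1}e^{-t}}{(i-1)!}\D_t(\phi,\psi)\dd t,\qquad\|z_0\|_2^2-\|z\|_2^2=\int_0^\infty\frac{t^{2i-1}e^{-t}}{(2i-1)!}\D_t(\phi,\phi)\dd t.$$
As $i\geq k$, these are $O([\psi]\delta)$ and $O(\delta)$ by \eqref{Dint} and \eqref{Ddom}. The identity $\|z-Jz_0\|_2^2=\|z\|_2^2-\|z_0\|_2^2+2\la Jz_0-z,Jz_0\ra$ completes the proof of \eqref{ws}.

Let $\Psi\in C^\infty(\R^2)$ vanish whenever its first variable is at most $1/2$, and expand $\Psi(w,\Delta_gw)$ around $(Jw_0,J\Delta w_0)$. The first estimate in \eqref{ws} controls the linear terms, because $\partial_i\Psi(w_0,\Delta w_0)$ are radial functions in $C_0^\infty$. The second estimate and \eqref{bounds} control the quadratic remainder. Thus
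\begin{equation}\label{mom}
\int_M\Psi(w,\Delta_gw)\dd m=\int_{\R^n}\Psi(w_0,\Delta w_0)\dd x+O(\delta).
\end{equation}

\medskip
{\bf Step 3.} {\it Hessian estimate.} Put
$$E=\nabla^2w+g,\qquad e=\Delta_gw+n,\qquad Q=|\nabla w|^2+2w-2.$$
The corresponding quantities for $w_0$ vanish on $\{w_0>1/2\}$. Let $\chi\in C^\infty(\R)$ vanish on $(-\infty,1/2]$. Then
\begin{equation}\label{lin}
\int\chi(w)e\dd m=O(\delta),\qquad\int\chi(w)e^2\dd m=O(\delta),\qquad\int\chi(w)Q\dd m=O(\delta).
\end{equation}
All three follow from \eqref{mom}. For the last one, first write $\int\chi(w)|\nabla w|^2=-\int(\int_0^w\chi)\Delta_gw$, and likewise on $\R^n$.

Next we show that, for fixed $1/2<a_1<a_2<1$,
\begin{equation}\label{Q2}
\int_{\{a_1\leq w\leq a_2\}}Q^2\dd m\lesssim\delta.
\end{equation}
Take $0\leq\chi\in C_0^\infty(\frac12,1)$ equal to $1$ on $[a_1,a_2]$, and let $\sigma(a)=\sqrt{(2-2a)_+}$ and $X(a)=\int_0^a\chi\sigma$. Choose $s>0$ with $\chi(w_0)=0$ on $\{|x|\leq2s\}$, and let $\psi={\rm div}(x/\max\{|x|,s\})$. This function equals $n/s$ for $|x|<s$ and $(n-1)/|x|$ for $|x|>s$, so it is a bounded element of $\K$. By \eqref{PS}, integration by parts and the Hardy--Littlewood inequality,
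$$\int(\chi\sigma)(w)|\nabla w|\dd m=\|\nabla X(w)\|_1\geq\|\nabla (X(w))^\star\|_1\geq\la (X(w))^\star,\psi\ra\geq\la X(w),J\psi\ra.$$
Since $\psi X'(w_0)\in C_0^\infty$, Taylor's formula and \eqref{ws} show that the last term is $\la X(w_0),\psi\ra+O(\delta)$. Moreover, by integration by parts and \eqref{mom},
$$\la X(w_0),\psi\ra=\int_{\R^n}(\chi\sigma^2)(w_0)\dd x=\int(\chi\sigma^2)(w)\dd m+O(\delta).$$
Together with \eqref{lin}, this gives
$$\int\chi(w)\big(|\nabla w|-\sigma(w)\big)^2\dd m=\int\Big(\chi(w)Q+2(\chi\sigma^2)(w)-2(\chi\sigma)(w)|\nabla w|\Big){\rm d}m\lesssim\delta.$$
On the support of $\chi(w)$ we have $Q=|\nabla w|^2-\sigma(w)^2$, so \eqref{Q2} follows from \eqref{bounds}.

Bochner's formula and ${\rm Ric}\geq0$ give $\frac12\Delta_gQ\geq|E|^2-e+g(\nabla w,\nabla e)$. Now let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0.6]$ and to $1$ on $[0.7,\infty)$. Multiply by the compactly supported function $\chi(w)$, integrate by parts, and substitute $|\nabla w|^2=Q+2-2w$ and $\Delta_gw=e-n$. With $\chi$ and its derivatives evaluated at $w$, the result is
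\begin{align*}
\int\chi|E|^2\dd m\leq{}&\int\Big(\tfrac12\chi''Q^2+\tfrac32\chi'Qe+\chi e^2\Big){\rm d}m\\
&+\int\Big(\big((1-w)\chi''-\tfrac n2\chi'\big)Q+\big((2-2w)\chi'+(1-n)\chi\big)e\Big){\rm d}m.
\end{align*}
Every term on the right is $O(\delta)$, by \eqref{lin}, \eqref{Q2} and the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{hess}
\int_{\{w\geq0.7\}}|E|^2\dd m\lesssim\delta.
\end{equation}

\medskip
{\bf Step 4.} {\it Comparison of $b$ and $\rho$ near the center.} Let $x_0$ be a maximum point of $w$, and let $a=w(x_0)$ and $\rho=d(x_0,\cdot)$. Since $\delta$ is small, \eqref{ws} gives $a\geq0.9$. The function $z=a-w\geq0$ satisfies $P_tz-z=\int_0^tP_s\Delta_gz\dd s$. By \eqref{bounds} and \eqref{grad},
$$|P_tz-z|\lesssim t,\qquad|\nabla(P_tz-z)|\lesssim\sqrt t,\qquad|\Delta_gP_tz|\lesssim1.$$
So \eqref{LY} gives $|\nabla z|\lesssim(z+t)/\sqrt t$ for all $t>0$, that is, $|\nabla z|\lesssim\sqrt z$. Since $z(x_0)=0$, it follows that
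\begin{equation}\label{near}
a-w\lesssim\rho^2,\qquad|\nabla w|\lesssim\rho.
\end{equation}
Fix $r_0=r_0(n,k)\in(0,1/2]$ such that $w\geq0.7$ on $B=B(x_0,r_0)$. By \eqref{BG} and the bound on $\|w\|_2$, we have $m(B)\asymp1$. Consequently
\begin{equation}\label{volup}
m(B(x_0,R))\lesssim R^n,\qquad R\geq r_0.
\end{equation}

For a.e.\ $y\in B$, let $\gamma_y:[0,1]\to B$ be the unique minimizing geodesic from $x_0$ to $y$. Bishop's comparison for the Jacobian of $\exp_{x_0}$ and \eqref{hess} give
$$\int_B|E|^2(\gamma_y(s))\dd m(y)\leq s^{-n}\int_B|E|^2\dd m\lesssim s^{-n}\delta,\qquad0<s\leq1.$$
The field $Z_y(s)=\nabla w(\gamma_y(s))+s\dot\gamma_y(s)$ has covariant derivative $E\dot\gamma_y$. By \eqref{near}, $|Z_y(s)|\lesssim\eta$ for $s\leq\eta$. Therefore $\Xi(y)=\max_{s\in[0,1]}|Z_y(s)|$ satisfies
\begin{equation}\label{Xi}
\int_B\Xi\dd m\lesssim\eta+\sqrt\delta\int_\eta^1s^{-n/2}\dd s\lesssim\eta+\sqrt\delta\,\eta^{1-n/2}=2\eta.
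\end{equation}
This is where $n\geq3$ is used, and where the exponent $1/n$ arises. Integrating $g(Z_y,\dot\gamma_y)$ over $[0,1]$, and evaluating $Z_y$ at $s=1$, we obtain a.e.\ on $B$
$$|w-a+\rho^2/2|\leq\Xi,\qquad\big||\nabla w|-\rho\big|\leq\Xi,\qquad\text{and so}\qquad|Q-2(a-1)|\lesssim\Xi.$$

Let $B'=B\cap\{w\leq1-r_0^2/16\}$. On $\{b\geq r_0/2\}$ we have $Jw_0\leq1-r_0^2/8$, so \eqref{ws} gives $m(B\setminus B')\leq\omega_n(r_0/2)^n+O(\delta)$. Hence $m(B')\geq\omega_nr_0^n/2$. Integrating the last pointwise estimate over $B'$ and using \eqref{Q2} and \eqref{Xi}, we find $|a-1|\lesssim\eta$. It follows that $\int_B|w-w_0\circ\rho|\dd m\lesssim\eta$, and by \eqref{ws},
$$\int_B|w_0\circ\rho-Jw_0|\dd m\lesssim\eta.$$
Put $\mu(r)=m(\{\rho<r\leq b\})$. For Lipschitz $\psi\in\K$, the layer cake formula gives
\begin{equation}\label{mu}
\int_0^R|\psi'|\mu\dd r\leq\int_{B(x_0,R)}(\psi\circ\rho-J\psi)_+\dd m,\quad\text{with equality if }R=\infty.
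\end{equation}
Taking $\psi=w_0$ and $R=r_0$, we conclude that
\begin{equation}\label{core}
\int_0^{r_0}r\mu(r)\dd r\lesssim\eta.
\end{equation}

\medskip
{\bf Step 5.} {\it Global comparison of $b$ and $\rho$.} The heat flow carries \eqref{core} to all larger scales. Let $\zeta=(r_0^2-r^2)_+$ and $\zeta_t=P_t^0\zeta$. By \eqref{mu} and \eqref{core}, $\|(\zeta\circ\rho-J\zeta)_+\|_1\lesssim\eta$. For $t\geq r_0^2$, formula \eqref{sinh} and the bounds $x\leq\sinh x\leq xe^x$, $x\geq0$, give
$$rt^{-n/2-1}e^{-r^2/4t}\lesssim|\zeta_t'(r)|\lesssim rt^{-n/2-1}e^{-(r-r_0)_+^2/4t}.$$
In particular $[\zeta_t]\lesssim t^k$. Expanding the square and using \eqref{Ddom}, we get
$$\|P_tJ\zeta-J\zeta_t\|_2^2=2\D_t(\zeta,\zeta_t)-\D_{2t}(\zeta,\zeta)\leq2\D_t(\zeta,\zeta_t)\lesssim t^k\D(t).$$
Given $R\geq r_0$, by \eqref{Dint} there is $t\in[R^2,2R^2]$ with $t^k\D(t)\lesssim\delta$. By \eqref{CY},
$$\zeta_t\circ\rho-J\zeta_t\leq P_t\big((\zeta\circ\rho-J\zeta)_+\big)+(P_tJ\zeta-J\zeta_t).$$
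We integrate the positive part over $B(x_0,2R)$ and use \eqref{mu} and \eqref{volup}. Since $|\zeta_t'|\gtrsim R^{-n-1}$ on $[R,2R]$, we obtain
$$R^{-n-1}\int_R^{2R}\mu\dd r\lesssim\eta+R^{n/2}\sqrt\delta\lesssim R^{n/2}\eta.$$
As $|W'(r)|\asymp r(1+r)^{-2n-2}$, this gives $\int_R^{2R}|W'|\mu\dd r\lesssim R^{-n/2}\eta$. Summing over $R=2^ir_0$, $i\geq0$, and adding \eqref{core}, we arrive at
\begin{equation}\label{plus}
\int_M(W\circ\rho-JW)_+\dd m=\int_0^\infty|W'|\mu\dd r\lesssim\eta.
\end{equation}
On the other hand, by \eqref{BG},
$$\int_M(W\circ\rho-JW)\dd m=\int_0^\infty|W'(r)|\big(m(B(x_0,r))-\omega_nr^n\big)\dd r\gtrsim\frac{m(B(x_0,1))}{\omega_n}-1\geq0.$$
Thus \eqref{plus} bounds the second term in \eqref{stability}, and it also gives $\|W\circ\rho-JW\|_1\lesssim\eta$. Together with \eqref{uJW}, this proves (i).

\medskip
(ii) Here the constants may depend on the manifold. Let $h$ be a smooth concave function with $h(r)=r$ near $0$ and $h(r)=\theta^{1/(n-1)}(r+1)$ for large $r$. The metric $g={\rm d}r^2+h(r)^2g_{\mathbb S^{n-1}}$ on $M=\R^n$ has nonnegative sectional curvature and asymptotic volume ratio $\theta$. Let $s$ be a smooth positive function on $M$ equal to $r+1$ for large $r$. Outside a compact set, the operator $\Delta_g$ on functions of $s$ and the measure $m$ are given by the Euclidean formulas in the radius $s$.

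For large $R$ put $\phi=\Phi(\cdot/R)$, $\phi_t=P_t^0\phi$, $f=\phi\circ s$ and $\ell(t)=1+t/R^2$. By the Euclidean heat kernel formula and \eqref{gauss},
$$\|\phi_t\|_\infty+\|P_tf\|_\infty\lesssim\ell(t)^{-n/2},\qquad\|\nabla^2\phi_t\|_\infty\lesssim R^{-2}\ell(t)^{-n/2-1}.$$
The function $(\partial_t-\Delta_g)(\phi_t\circ s)$ is supported in a fixed compact set, where it is $O(\|\nabla^2\phi_t\|_\infty)$. So Duhamel's formula gives
$$|\la f,P_tf-\phi_t\circ s\ra|\lesssim R^{-2}\int_0^t\ell(t-\tau)^{-n/2}\ell(\tau)^{-n/2-1}\dd\tau\lesssim\ell(t)^{-n/2}.$$
Also, $\la f,\phi_t\circ s\ra=\la\phi,\phi_t\ra+O(\ell(t)^{-n/2})$. We integrate against $t^{k-1}$, using $k<n/2$ and $\|I^0_k\Phi\|_2^2=\Lambda_k$, see \cite{Lieb}. This yields
$$\|I_kf\|_2^2=\Lambda_kR^{n+2k}+O(R^{2k}),\qquad\text{while}\qquad\|f\|_{q'}^{q'}=R^n+O(1).$$
Hence $\hat f=f/\|f\|_{q'}$ satisfies $\|I_k\hat f\|_2^2=\Lambda_k+O(R^{-n})$. By \eqref{dense}, $L^{k/2}C_0^\infty(M)$ is dense in $L^2$. So there is $u_R\in C_0^\infty(M)$ with $\|u_R\|_q=1$ and
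$$1\geq\la\hat f,|u_R|\ra\geq\la\hat f,u_R\ra=\la I_k\hat f,L^{k/2}u_R\ra\geq\big(1-O(R^{-n})\big)\sqrt{1+\delta(u_R)}.$$
Thus $\delta(u_R)\lesssim R^{-n}$, and $\||u_R|^q-\hat f^{q'}\|_1\to0$ by \eqref{hell}. In particular, a set of measure $O(R^n)$ carries at least $3/4$ of the mass of $|u_R|^q$. Since $W_\lambda\lesssim\lambda^{-n}$, there is $C_1$ such that the first term in \eqref{stability} is at least $1/2$ whenever $\lambda>C_1R$.

It remains to consider $\lambda\leq C_1R$. For any $x_0$, put $\nu(r)=(m(B(x_0,r))/\omega_n)^{1/n}$. The coarea formula and \eqref{iso} give $\nu'\geq1$ a.e. The manifold has bounded curvature and positive injectivity radius, and $\theta<1$. Hence there are $r_1,c>0$, independent of $x_0$, with $\nu(r_1)\geq r_1+c$. Therefore
\begin{equation}\label{shift}
\nu(r)\geq r+c,\qquad r\geq r_1.
\end{equation}
By \eqref{BG}, the second term in \eqref{stability} is at least $\nu(C_1R)/(C_1R)-1\geq c/(C_1R)$. So, for every choice of $x_0$ and $\lambda$, the left side of \eqref{stability} is $\gtrsim R^{-1}\gtrsim\delta(u_R)^{1/n}$. As $\delta(u_R)\to0$, (ii) follows. \hfill$\square$

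\section{Final remarks}

We record two consequences of the proofs and two questions which they leave open.

(a) Steps 3 and 4 of Section \ref{sec2} also give the sharp Hardy--Littlewood--Sobolev inequality on $(M,g)$. With respect to $v_g$, the norm of $I_k:L^p\to L^q$ is $\theta^{-k/n}$ times the Euclidean one for all $1<p<n/k$. The value of the Euclidean norm, which is unknown for most $p$, plays no role in the argument.

(b) Estimate \eqref{shift} holds on every manifold of our class with $0<\theta<1$, bounded curvature and positive injectivity radius. On such a manifold, Theorem \ref{stab} (i) forces $\lambda\geq c\,\delta(u)^{-1/n}$ for small $\delta(u)$, where $c=c(M,k)>0$. This quantifies Theorem \ref{main} (ii): almost extremals must spread out at a definite rate. The functions $u_R$ above show that the rate is sharp.

(c) Theorem \ref{stab} is restricted to $p=2$ and $n\geq3$, and it measures the distance between densities. We do not know the optimal exponent for $p\neq2$, or for the $L^q$-distance between $u$ and the bubbles.

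(d) Bochner's formula gives $\|\nabla^2u\|_2\leq\|\Delta_gu\|_2$. Hence, for $k=p=2$, the volume bound of Theorem \ref{main} also follows from the inequality with the full Hessian in place of the Laplacian. We do not know whether this stronger inequality holds with the constant $\theta^{-2/n}S_0$.

\end{document}
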